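\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Conn}{Conn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}

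\begin{document}

\title{Holomorphic connections with Hitchin monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be any compact Riemann surface of genus $g\geq2$ and $G$ any complex simple Lie group. We prove that a holomorphic principal $G$-bundle over $\Sigma$ admits a holomorphic connection whose monodromy is a Hitchin representation if and only if it is topologically trivial and admits an irreducible holomorphic connection. There are then infinitely many such connections with Zariski dense monodromy. This applies to the trivial bundle of every rank $n\geq 2$ over every $\Sigma$. For $n=2$ the monodromy is Fuchsian.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\Sigma$ be a compact Riemann surface of genus $g\geq2$. A representation of $\pi_1(\Sigma)$ in a complex Lie group defines a holomorphic bundle with a holomorphic connection. The construction is transcendental, and one can rarely say which bundles come from a given class of representations. For unitary representations the answer is the theorem of Narasimhan--Seshadri and Ramanathan \cite{Ra}: one obtains the polystable bundles. A question attributed to Bers by Katz \cite[pp.~555--556]{Ka} asks for the answer for Fuchsian representations in $\SL(2,\R)$.

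The classical example is the bundle underlying the projective structures on $\Sigma$. Its connections with Fuchsian monodromy are obtained by grafting \cite{Go,Ta}. Biswas, Dumitrescu, Heller and Heller \cite{BDHH} found in each genus one hyperelliptic surface over which the trivial rank two bundle has infinitely many connections with Fuchsian monodromy. Their method uses the symmetries of that surface, and also covers a real one-parameter family of bundles over it. Lin and Markovi\'c \cite{LM} then proved that every discrete faithful representation in $\SL(2,\C)$ is a monodromy on the trivial bundle over some Riemann surface, and that the surfaces which occur are dense in moduli space. These results concern rank two, and they do not allow the Riemann surface to be prescribed.

Here we prescribe the surface, the group and the bundle. Let $G$ be a connected complex simple Lie group with split real form $G_\R$. Compose a Fuchsian representation with the principal homomorphism $\SL(2,\R)\to G_\R$. The deformations of the result within $\mathrm{Hom}(\pi_1(\Sigma),G_\R)$, and their conjugates in $G$, are the \emph{Hitchin representations} \cite{Hi}. They are discrete and faithful \cite{La,FG}, and for $G=\SL(2,\C)$ they are the Fuchsian representations. Hitchin parametrized them by tuples $(b_1,\dots,b_r)$ of holomorphic differentials on $\Sigma$, of degrees $m_j+1$, where the $m_j$ are the exponents of $G$. We measure the size of a Hitchin representation by $|\rho|=\sum_j\sup|b_j|^{1/(m_j+1)}$, using the hyperbolic metric of $\Sigma$.

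Write $\Conn(P)$ for the affine space of holomorphic connections on a holomorphic principal $G$-bundle $P$. A connection is \emph{irreducible} if its monodromy lies in no proper parabolic subgroup. We prove

\begin{theo}[Main Theorem]\label{main}
Let $\Sigma$ be a compact Riemann surface of genus $g\geq2$, let $G$ be a connected complex simple Lie group, and let $P$ be a holomorphic principal $G$-bundle over $\Sigma$. The following are equivalent.
\begin{enumerate}
\item $P$ admits a holomorphic connection with Hitchin monodromy.
\item $P$ is topologically trivial and admits an irreducible holomorphic connection.
\end{enumerate}
If they hold, the connections whose monodromy is Hitchin and Zariski dense in $G$ form a Zariski dense subset of $\Conn(P)$. Moreover, there is $c>0$ such that, for all large $T$, these connections realize at least $c\,T^{(2g-2)\dim G}$ conjugacy classes of representations $\rho$ with $|\rho|\leq T$.
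\end{theo}

This answers the question of Bers for the Hitchin representations of every simple group. No stability or genericity is assumed, and topological triviality is automatic when $G$ is simply connected. The exponent $(2g-2)\dim G$ is the real dimension of the Hitchin component. Condition (2) is easy to check for the bundles that come from unitary representations.

\begin{cor}\label{cor1}
Every topologically trivial polystable $G$-bundle over $\Sigma$ admits infinitely many gauge classes of holomorphic connections with Zariski dense Hitchin monodromy. In particular this holds for $\OO_\Sigma^{\oplus n}$, with monodromy in $\SL(n,\R)$, for every $n\geq2$ and every compact Riemann surface $\Sigma$ of genus at least two.
\end{cor}

The Main Theorem of \cite{BDHH} is the case where $n=2$ and $\Sigma$ is the curve $Y^{g+1}=(Z^2-1)/(Z^2+1)$. For $n\geq3$ the connections in Corollary \ref{cor1} cannot be induced from rank two, since their monodromy is Zariski dense. Polystability cannot be weakened to semistability; see Remark \ref{semistable}.

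As in \cite{BDHH,LM}, connections on the trivial bundle give holomorphic curves in quotients of $G$.

\begin{cor}\label{cor2}
Let $G$ be simply connected. For every $\Sigma$ there are a discrete Zariski dense subgroup $\Gamma\subset G$ and a holomorphic map $\Sigma\to G/\Gamma$ that induces an isomorphism of fundamental groups.
\end{cor}

\section*{Strategy}

We intersect $\Conn(P)$ with the Hitchin component near infinity. Both are placed in the moduli space of $\hbar$-connections, where large connections degenerate to Higgs bundles as $\hbar\to0$. The Higgs bundles fiber over the Hitchin base $B$, and the general fiber is an abelian variety.

The first step is algebraic. Proposition \ref{dominance} shows that the limit of $\hbar\cdot\Conn(P)$ has a component which dominates $B$. The Higgs fields on $P$ itself need not do so; they fail to for the trivial rank two bundle over a hyperelliptic curve of genus at least three. The right component is detected by the order of vanishing of a section of the determinant line bundle, by the extremal argument familiar from Zariski's lemma on fibered surfaces.

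The second step is analytic. Theorem \ref{limit} computes the limits of large connections with Hitchin monodromy. A bounded change in the periods of the Higgs field leaves the limit point in $B$ unchanged, but moves the limit through the whole abelian variety. A local section of the Hitchin fibration meets a fiber transversally, so a degree argument produces intersection points, one for each lattice point in a large region.

Comparing large holomorphic connections with large solutions of Hitchin's equations is also the starting point of \cite{LM}. For projective structures such comparisons go back to \cite{Ta,Du}. The picture of large solutions as abelian away from the branch points, with a universal model near them, is due to \cite{GMN,MSWW,Mo,Fr}. The estimates in Section \ref{sec:metric} adapt this picture to the group $G$, using the real symmetry and the maximum principle in the manner of \cite{LiMo,MS}. The appendix identifies the model with the Airy equation by a classical Stokes computation.

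\section{Preliminaries: Higgs bundles and $\hbar$-connections}\label{sec:prelim}

Until Section \ref{sec:proofs} the group $G$ is simply connected. Let $K$ be the canonical bundle of $\Sigma$, and put $d=(g-1)\dim G$.

Let $\fg$ be the Lie algebra of $G$, with Killing form $\kappa$, Cartan subalgebra $\ft$ and Weyl group $W$. Fix a Chevalley basis, with root vectors $e_\alpha$ and coroots $\alpha^\vee=[e_\alpha,e_{-\alpha}]$. The coroots span a lattice $\ft_\Z$ and a real form $\ft_\R$ of $\ft$. A bar denotes conjugation with respect to $\ft_\R$. Let $\theta_0$ and $\tau_0$ be the linear and the antilinear involution of $\fg$ with $e_\alpha\mapsto-e_{-\alpha}$ and $\alpha^\vee\mapsto-\alpha^\vee$. We write $\iota_\alpha$ for the root homomorphism $\SL(2,\C)\to G$ and for its differential.

A \emph{metric} on a $G$-bundle is a reduction to the maximal compact subgroup defined by $\tau_0$. It gives an antilinear involution $\tau$ of the adjoint bundle and a Hermitian metric $h(u,v)=-\kappa(u,\tau v)$, and is determined by either. Let $A_h$ be its Chern connection and put $u^*=-\tau u$. The metric is \emph{harmonic} for a Higgs field $\Phi$ if $A_h+\Phi+\Phi^*$ is flat. Gauge transformations act by $\nabla.\gamma=\gamma^{-1}\circ\nabla\circ\gamma$.

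\subsection{The Hitchin section}\label{ss:section}
Choose homogeneous generators $p_1,\dots,p_r$ of the invariant polynomials on $\fg$. The Hitchin base $B=\bigoplus_jH^0(\Sigma,K^{m_j+1})$ has dimension $d$ and carries the action $t\cdot b=(t^{m_j+1}b_j)_j$. We use the following results of Hitchin \cite{Hi}.

There is a topologically trivial bundle $P_0$ with Higgs fields $\Phi_b$, holomorphic in $b\in B$, such that $p_j(\Phi_b)=b_j$ and $(P_0,\Phi_{t\cdot b})\cong(P_0,t\Phi_b)$. Every value of $\Phi_b$ is regular, that is, has a centralizer of dimension $r$. The Lie algebra bundle $\ad P_0$ has a holomorphic involution $\theta$ with $\theta\Phi_b=-\Phi_b$ for all $b$. Each $\Phi_b$ has a unique harmonic metric, which is $\theta$-invariant. Let $\nabla_b$ be the resulting flat connection and $\rho_b$ its monodromy. Then $b\mapsto[\rho_b]$ is continuous and injective, and the $\rho_b$ are Hitchin representations. Up to conjugation and central characters, all Hitchin representations arise in this way.

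By Kostant \cite{Ko}, the gradients of the $p_j$ at a regular element form a basis of its centralizer. Hence the centralizers of $\Phi_b$ form a subbundle
\[
\fc_b\cong\textstyle\bigoplus_jK^{-m_j}
\]
of $\ad P_0$. Since $H^0(\Sigma,\fc_b)=0$, the reductive representation $\rho_b$ has finite centralizer, so it is irreducible. The map $-\theta$ fixes all $\Phi_b(x)$, whose invariants are arbitrary, so it preserves each $p_j$. It therefore fixes the gradients at $\Phi_b(x)$, which means that
\begin{equation}\label{minus}
\theta=-1\quad\text{on }\fc_b.
\end{equation}

\subsection{The Hodge moduli space}\label{ss:hodge}
An $\hbar$-connection is $\hbar$ times a holomorphic connection if $\hbar\neq0$, and a Higgs field if $\hbar=0$. We recall Simpson's construction \cite{Si2,Si3}. The semistable $G$-bundles with $\hbar$-connection, framed at a point, have a fine moduli scheme $\mathcal R$. Its good quotient $\M=\mathcal R/\!/G$ is quasi-projective and has a morphism $\hbar\colon\M\to\C$, with fibers $\M_\hbar$. Over $\hbar\neq0$ the stable points of $\mathcal R$ are given by the irreducible connections. Scaling defines an action of $\C^*$, and $\lim_{t\to0}t\cdot m$ exists in $\M_0$ for every $m\in\M$ \cite[Corollary 10.3]{Si3}. The Hitchin map $\chi=(p_1,\dots,p_r)\colon\M_0\to B$ is proper \cite{Fa,Si2}.

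Fix an embedding $G\subset\SL(N,\C)$ and write $E$ for the vector bundle associated with a $G$-bundle. There is an ample line bundle $\Theta$ on $\M$ whose pull-back to the base of any family is, functorially, a fixed power of the determinant of cohomology $\det R\Gamma(\Sigma,E)$. This is part of the construction in \cite[I, \S4]{Si2}. Indeed, the moduli space for $\mathrm{GL}(N,\C)$ is polarized by a product of powers of the lines $\det H^0(\Sigma,E(kx))$, for a point $x$ and two large integers $k$. These lines are identified with $\det R\Gamma(\Sigma,E)$ when $\det E$ is trivialized, and the morphism from $\M$ to that moduli space is affine.

\subsection{Cameral curves}\label{ss:cameral}
The cameral curve $\pi\colon S_b\to\Sigma$ is the $W$-cover cut out in the total space of $\ft\otimes K$ by the equations $p_j=b_j$. It carries a tautological $W$-equivariant $\ft$-valued $1$-form $\lambda_b$. There is a nonempty $\C^*$-invariant Zariski open set $B'\subset B$ over which the following hold; see \cite[\S III]{Fa}, \cite[\S4]{Ng} and \cite{DP}.
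\begin{itemize}
\item[(C1)] The discriminant $\prod_\alpha\alpha(\lambda_b)$ has simple zeros on $\Sigma$, called the \emph{branch points}. The curve $S_b$ is smooth and connected.
\item[(C2)] Diagonalizing $\Phi_b$ identifies $\fc_b$ with the sheaf of $W$-equivariant holomorphic $\ft$-valued functions on $S_b$, and $\Phi_b$ with $\lambda_b$.
\item[(C3)] The Higgs bundles in $\chi^{-1}(b)$ are stable with only central automorphisms, and $\chi$ is a submersion there. The fiber is an abelian variety, with universal covering
\[
H^1(\Sigma,\fc_b)\longrightarrow\chi^{-1}(b),\qquad[\xi]\longmapsto(P_0,\dbar+\xi,\Phi_b).
\]
\end{itemize}
As $S_b$ is connected and $W$ acts irreducibly on $\ft$, we have
\begin{equation}\label{nondeg}
\beta(\lambda_b)\not\equiv0\quad\text{for all }\beta\in\ft^*\setminus\{0\}.
\end{equation}

By (C3) and Serre duality, the deformations of a Higgs bundle in $\chi^{-1}(B')$ are unobstructed. Near such a point $\M$ is the Kuranishi space, so it is smooth, $\hbar$ is a submersion, and $C^\infty$ convergence modulo gauge implies convergence in $\M$. We use this in the following form.
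\begin{itemize}
\item[(C4)] Consider a sequence of $\hbar_n$-connections and a Higgs bundle in $\chi^{-1}(B')$, all smoothly trivialized over a fixed open cover. Suppose that $\hbar_n\to0$, and that the transition functions, the coefficients of the $\dbar$-operators and the coefficients of the $\hbar_n$-connections converge locally uniformly to those of the Higgs bundle. Then the sequence converges to it in $\M$.
\end{itemize}
Indeed, solving the $\dbar$-equation on small discs gives holomorphic frames that converge in $W^{1,p}$, $p>2$. In these frames all the data are holomorphic and converge in $L^p$, hence with all derivatives.

\section{Degeneration of the connections on a fixed bundle}\label{sec:alg}

In this section $P$ admits an irreducible holomorphic connection. A \emph{slice} is a smooth irreducible locally closed subvariety $Y\subset\Conn(P)$ of dimension $d$, consisting of irreducible connections, such that $Y\to\M_1$ has finite fibers. Write $[Y]$ for its image.

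\begin{lemma}\label{slice}
Every nonempty Zariski open subset of $\Conn(P)$ contains a slice.
\end{lemma}

\begin{proof}
The irreducible connections form a nonempty Zariski open set. The fibers of its map to $\M_1$ are the orbits of $\mathrm{Aut}(P)$, which acts with finite stabilizers. By Riemann--Roch and Serre duality, the image has dimension
\[
h^0(\ad P\otimes K)-h^0(\ad P)=d.
\]
So at a general point the map has rank $d$. Take a $d$-dimensional affine subspace through this point, transverse to the fiber, and pass to a Zariski open subset.
\end{proof}

The next lemma is where the presence of a connection is used. Let $\Delta$ be the unit disc, with coordinate $s$, and $\Delta^*=\Delta\setminus\{0\}$.

\begin{lemma}\label{order}
Let $\mathcal E$ be a holomorphic $\SL(N,\C)$-bundle on $\Sigma\times\Delta$, with holomorphic connections $\nabla^s$ on $\mathcal E|_{\Sigma\times\{s\}}$ depending holomorphically on $s\in\Delta$. Suppose that over $\Sigma\times\Delta^*$ it is identified with the pull-back of an $\SL(N,\C)$-bundle $E$ on $\Sigma$. Then the section of $\det R\Gamma(\Sigma,\mathcal E)$ over $\Delta^*$ given by a nonzero element of $\det R\Gamma(\Sigma,E)$ extends over $0$ without zero or pole.
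\end{lemma}

\begin{proof}
Extend $\mathcal E$ to $\Sigma\times\C P^1$ as the pull-back of $E$ over $s\neq0$. The section trivializes $\det R\Gamma(\Sigma,\mathcal E)$ over $\C P^1\setminus\{0\}$, so it suffices to show that this line bundle has degree zero. Since $c_1(\mathcal E)=0$, the degree is $\int\mathrm{ch}_2(\mathcal E)$ by Grothendieck--Riemann--Roch.

The holomorphic connections on $E$ form an affine space. Using a cut-off function of $|s|$, we can thus extend $(\nabla^s)_{|s|\leq2/3}$ to a smooth family of holomorphic connections parametrized by $\C P^1$. Complete it to a connection on $\mathcal E$ that is compatible with the holomorphic structure and is the product connection in the $\C P^1$ direction for $|s|\geq1/3$. In a local holomorphic frame it reads $d+a\,dz+a'\,ds$, with $\partial_{\bar z}a=0$. Its curvature $F$ has $F_{z\bar z}=F_{\bar z\bar s}=0$. Therefore $\tr(F\wedge F)$ is a multiple of
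\[
\tr(\partial_{\bar s}a\cdot\partial_{\bar z}a').
\]
The first factor vanishes for $|s|<2/3$ and the second for $|s|>1/3$. So $\mathrm{ch}_2(\mathcal E)=0$.
\end{proof}

\begin{proposition}\label{dominance}
Let $Y$ be a slice. There are a nonempty open set $U\subset B'$, an integer $k\geq1$, and a holomorphic map $(s,b)\mapsto\sigma(s,b)\in\M$, defined for small $s\in\C$ and $b\in U$, such that
\[
\chi(\sigma(0,b))=b,\qquad\sigma(s,b)\in s^k\cdot[Y]\quad\text{for }s\neq0.
\]
\end{proposition}

\begin{proof}
The morphism $Y\times\C^*\to\M$, $(\nabla,\hbar)\mapsto(P,\hbar\nabla)$, has finite fibers. By Zariski's main theorem, $Y\times\C^*$ is an open subset of a normal irreducible variety $Z$ of dimension $d+1$ to which it extends as a finite morphism $\nu\colon Z\to\M$. The closed set $\nu(Z)$ contains the limits of the $\C^*$-orbits of the points of $[Y]$. Hence
\[
\mathrm{div}(\hbar\circ\nu)=\textstyle\sum_jk_jD_j,\qquad k_j>0,
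\]
is a nonempty sum of prime divisors. The underlying bundle is constant over $Y\times\C^*$. So a nonzero element of $\det R\Gamma(\Sigma,E)$ gives a nowhere vanishing section $f$ of $\nu^*\Theta$ over $Y\times\C^*$, which we regard as a rational section over $Z$.

We claim that $f$ has order zero along every prime divisor $D$ other than the $D_j$. Take a smooth pointed curve $(C,0)\to Z$ that sends $0$ to a general point of $D$ and $C\setminus\{0\}$ into $(Y\times\C^*)\setminus D$. The map $\mathcal R\times_\M C\to C$ is a good quotient. So the closure of the preimage of $C\setminus\{0\}$, being closed and invariant, maps onto $C$. After replacing $C$ by a branched cover of a neighborhood of $0$, we can therefore lift $C\to\M$ to $\mathcal R$. Over $C\setminus\{0\}$, the lifted family and the family pulled back from $Y\times\C^*$ are pointwise isomorphic, because the latter is stable. After a further cover they are isomorphic as families near $0$. Since $\hbar\neq0$ at $0$, we may divide by $\hbar$ and apply Lemma \ref{order}. Thus the pull-back of $f$ has order zero at $0$. This order is a positive multiple of the order of $f$ along $D$, and the claim follows.

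Consequently $\mathrm{div}(f)=\sum_ja_jD_j$. Number the divisors so that $a_1/k_1$ is maximal. The rational section $\hbar^{a_1}f^{-k_1}$ of $\nu^*\Theta^{-k_1}$ has divisor $\sum_j(a_1k_j-k_1a_j)D_j$. So it is regular, and it does not vanish identically on $D_1$.

The map $\chi\circ\nu\colon D_1\to B$ is proper, and both sides have dimension $d$. If it were not surjective, every point of $D_1$ would lie on a complete curve inside a fiber. Then $\nu^*\Theta^{-k_1}$ would have a nonzero section on an irreducible complete curve, which is impossible since $\nu^*\Theta$ is ample. So the map is surjective.

Choose a general point of $D_1$. It lies over $B'$, the varieties $Z$ and $D_1$ are smooth there, and $\chi\circ\nu|_{D_1}$ is a local biholomorphism. Near it, the complement of $Y\times\C^*$ is $D_1$. Take local coordinates $(s,b)$ on $Z$ with $\hbar=s^{k_1}$, and with $b=\chi\circ\nu$ on $D_1$. In these coordinates $\nu$ is the required map $\sigma$.
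\end{proof}

\section{Harmonic metrics for large Higgs fields}\label{sec:metric}

Fix sequences $b_n\to b_\infty$ in $B'$ and $t_n\to+\infty$. We drop the index and write $b,t,\Phi,\fc,\lambda$ for $b_n,t_n,\Phi_{b_n},\fc_{b_n},\lambda_{b_n}$. Let $h$ be the harmonic metric of $(P_0,t\Phi)$, and let
\[
\nabla=A_h+t(\Phi+\Phi^*),
\]
which is gauge equivalent to $\nabla_{t\cdot b}$. A quantity is \emph{exponentially small} if it is $O(e^{-\varepsilon t})$ for some $\varepsilon>0$. All constants are independent of $n$.

\subsection{The two models}\label{ss:models}
Away from the branch points, $P_0$ has local holomorphic frames in which $\fc=\ft$ and $\theta=\theta_0$. To obtain one, conjugate $\Phi$ into $\ft$. By \eqref{minus} we then have $\theta=\exp(\ad u)\theta_0$ for a holomorphic $\ft$-valued function $u$, and we change the frame by $\exp(u/2)$. We call these frames \emph{diagonal}.

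Two diagonal frames differ by elements of the normalizer of $\ft$ whose adjoint action commutes with $\theta_0$. These form a finite group, generated by elements of finite order of the maximal torus and by the elements $\iota_\alpha\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. This group preserves $\tau_0$. So there are a metric $h^\circ$ and a flat connection $A^\circ$, defined away from the branch points, for which all diagonal frames are unitary and parallel. The $h^\circ$-adjoint of $u\in\fc$ is $\bar u$. The metric $h^\circ$ is $\theta$-invariant and harmonic for $t\Phi$, with flat connection
\[
\nabla^\circ=A^\circ+t(\Phi+\ol\Phi).
\]

For the branch points, let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices and put
\[
\varphi=\begin{pmatrix}0&z\\1&0\end{pmatrix}dz.
\]
Choose $q\in\mathrm{SU}(2)$ with $q\sigma_3q^{-1}=\sigma_1$ and $q\sigma_2q^{-1}=\sigma_3$. Let $\theta_\alpha$ be the conjugate of $\theta_0$ by $\Ad\iota_\alpha(q)$. It commutes with $\tau_0$, equals $-1$ on $\ker\alpha$, and acts on $\iota_\alpha(\mathfrak{sl}(2,\C))$ as conjugation by $\sigma_3$.

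\begin{lemma}\label{normal}
On a disc $D$ around a branch point of $b_\infty$ there are a root $\alpha$, a coordinate $z$, a holomorphic function $\mu\colon D\to\ker\alpha$, and a holomorphic frame of $P_0$ in which
\[
\Phi=\iota_\alpha(\varphi)+d\mu,\qquad\theta=\theta_\alpha.
\]
The coordinate, the function and the frame depend holomorphically on $b$ near $b_\infty$.
\end{lemma}

\begin{proof}
By (C1), a component of $\pi^{-1}(D)$ is a double cover of $D$ whose deck transformation is the reflection in a root $\alpha$. Only $\pm\alpha$ vanish anywhere on it, and $\alpha(\lambda)^2$ is a quadratic differential on $D$ with one simple zero. Choose $z$ with $\alpha(\lambda)^2=4z\,dz^2$. The component of $\lambda$ in $\ker\alpha$ descends to $D$, so
\begin{equation}\label{local}
\lambda=d\bigl(\tfrac23z^{3/2}\alpha^\vee+\mu\bigr).
\end{equation}
Both $\Phi$ and $\iota_\alpha(\varphi)+d\mu$ are everywhere regular, and they have the same invariants. On the regular set, $(p_1,\dots,p_r)$ is a submersion whose fibers are the orbits \cite{Ko}. So after shrinking $D$ the two are conjugate, holomorphically in $(z,b)$.

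In the resulting frame $\theta$ and $\theta_\alpha$ both equal $-1$ on $\fc$. Thus $\theta\theta_\alpha$ takes values in the centralizer of $\Phi$ in the adjoint group. At $z=0$ this centralizer is the product of a root subgroup and the kernel of $\alpha$ on the adjoint torus. It is abelian, and connected because $\alpha$ is primitive in the root lattice. Hence locally $\theta=\exp(\ad u)\theta_\alpha$ for a holomorphic section $u$ of $\fc$. Change the frame by $\exp(u/2)$.
\end{proof}

In this trivialization $\iota_\alpha(\diag(z^{1/4},z^{-1/4})\,q)$ is a diagonal frame. So $h^\circ$ is induced through $\iota_\alpha$ by $H^\circ=\diag(|z|^{-1/2},|z|^{1/2})$. Let $h'$ be the metric on $D$ induced by the smooth diagonal metric $H_t$ of \eqref{fiducial}, which is harmonic for $t\varphi$ with flat connection $\nabla^{(t)}$. Since $\mu$ commutes with the image of $\iota_\alpha$, the metric $h'$ is harmonic for $t\Phi$, with flat connection
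\begin{equation}\label{model}
\nabla'=\iota_\alpha(\nabla^{(t)})+t(d\mu+d\bar\mu).
\end{equation}
It is $\theta$-invariant. By \eqref{size}, $|\Phi|_{h'}$ is bounded, and $h'$ lies between $t^{-C}$ and $t^C$ times a constant metric.

\subsection{Comparison with the models}
We use Mochizuki's asymptotic orthogonality estimate \cite[\S2]{Mo}. Consider a harmonic vector bundle on a disc, with Higgs field $f\,dz$. Suppose that the eigenvalues of $f$ stay within $R/100$ of a fixed finite set, whose points have minimal distance $R\geq1$ and modulus at most $CR$. Then, on a smaller disc, the spectral projection for each cluster of eigenvalues differs from the orthogonal projection onto its image by $O(e^{-\varepsilon R})$ in the harmonic metric. The constants depend only on the rank, on $C$ and on the discs.

By \eqref{nondeg}, there are only finitely many points of $\Sigma$ over which two of the eigenvalues $0$ and $\alpha(\lambda_{b_\infty})$, for $\alpha$ a root, coincide. Call them \emph{exceptional}. They include the branch points.

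\begin{lemma}\label{decouple}
Let $\Omega\subset\Sigma$ be open and without exceptional points. Any $\theta$-invariant harmonic metrics for $t\Phi$ over $\Omega$ are exponentially close to $h^\circ$ on compact subsets of $\Omega$.
\end{lemma}

\begin{proof}
Work in a diagonal frame on a small disc. Let $\tau$ and $|\cdot|$ belong to the given metric, and write $\approx$ for equality up to an exponentially small error in this norm. Put $c=\kappa(e_\alpha,e_{-\alpha})>0$ and $a=|e_\alpha|$. As $\theta$ and $\tau$ are isometries, $|e_{-\alpha}|=|\tau e_\alpha|=a$. The spectral projection of $\ad\Phi$ onto $\C e_\alpha$ and the orthogonal projection are
\[
u\longmapsto c^{-1}\kappa(u,e_{-\alpha})\,e_\alpha\qquad\text{and}\qquad u\longmapsto-a^{-2}\kappa(u,\tau e_\alpha)\,e_\alpha.
\]
The functional $\kappa(\cdot,v)$ has norm $|v|$. So Mochizuki's estimate for $(\ad P_0,t\ad\Phi)$ gives
\[
ac^{-1}e_{-\alpha}+a^{-1}\tau e_\alpha\approx0.
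\]
The two terms have norms $a^2/c$ and $1$. Hence $a^2\approx c$ and $\tau e_\alpha\approx-e_{-\alpha}$. The Lie bracket has the same norm for all metrics, so $|\alpha^\vee|$ is bounded and $\tau\alpha^\vee=[\tau e_\alpha,\tau e_{-\alpha}]\approx-\alpha^\vee$. Therefore $\kappa(u,\tau v)\approx\kappa(u,\tau_0v)$ for all $u,v$ in the Chevalley basis.
\end{proof}

\begin{lemma}\label{close}
The difference $\nabla-\nabla^\circ$ is exponentially small, with respect to $h^\circ$, on compact sets without branch points of $b_\infty$. The difference $\nabla-\nabla'$ is exponentially small, with respect to $h'$, on a disc around each branch point.
\end{lemma}

\begin{proof}
Let $D$ be a small disc around any point, with no exceptional point on its boundary. If the center is not a branch point, put $h'=h^\circ$ and $\nabla'=\nabla^\circ$. Write $h=h's$ on $\ad P_0$, with $s$ positive and $\det s=1$. Both metrics are harmonic for $t\Phi$. By \cite[Lemma 3.1]{Si1}, the Laplacian of $\tr s$ is thus at least a positive constant times $|(\dbar s)s^{-1/2}|^2$.

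The nonnegative subharmonic function $\tr s-\dim\fg$ is exponentially small on $\partial D$, by Lemma \ref{decouple} applied to $h$ and $h'$. By the maximum principle it is exponentially small on $D$, and then so is $s-1$. Integrating the differential inequality against a cut-off function shows that
\[
a=A_h-A_{h'}=s^{-1}\partial_{h'}s
\]
is exponentially small in $L^2$ on a smaller disc. Hitchin's equations for the two metrics give $|\dbar a|\leq Ct^2|\Phi|^2|s-1|$, which is exponentially small as well. Passing to the constant metric of the holomorphic frame loses only a power of $t$. The interior estimate $\sup|a|\leq C(\|a\|_{L^2}+\sup|\dbar a|)$ now shows that $a$ is exponentially small on a still smaller disc. Finally, $\nabla-\nabla'=a+O(t\,|\Phi|\,|s-1|)$.
\end{proof}

Near a branch point, let $F=\frac23z^{3/2}\alpha^\vee+\mu$ be the primitive of $\lambda$ in \eqref{local}. By (C2) it is a holomorphic section of $\fc$.

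\begin{proposition}\label{inner}
There are a disc $D$ around each branch point of $b_\infty$ and smooth gauge transformations $\gamma$ over $D$ such that, in the frame of Lemma \ref{normal},
\[
\nabla.\gamma=d+2t\Phi,\qquad\exp\bigl(-t(F-\ol F)\bigr)\gamma\longrightarrow1.
\]
The convergence is uniform on compact subsets of the punctured disc.
\end{proposition}

\begin{proof}
Both $\nabla$ and $\nabla'$ are flat, so there is a unique $\gamma_0$ with $\nabla.\gamma_0=\nabla'$ that equals $1$ at the center. Since $|\Phi|_{h'}$ is bounded, the parallel transport of $\nabla'$ along a radius of length $\delta$ and its inverse have norm at most $e^{C\delta t}$. Lemma \ref{close} and Gronwall's inequality give $|\gamma_0-1|_{h'}=O(e^{(C'\delta-\varepsilon)t})$ on the disc of radius $\delta$, with $C'$ and $\varepsilon$ independent of $\delta$. Fix $\delta<\varepsilon/C'$.

With $\gamma_t$ from Lemma \ref{airy}, put $\gamma=\gamma_0\,\iota_\alpha(\gamma_t)\exp(t(\mu-\bar\mu))$. The first formula follows from \eqref{model}. For the second, note that
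\[
\exp(t(F-\ol F))=\iota_\alpha(U_t)\exp(t(\mu-\bar\mu))
\]
is $h^\circ$-unitary, so conjugation by it preserves the convergence $\gamma_0\to1$. It remains to use $U_t^{-1}\gamma_t\to1$.
\end{proof}

\section{Limits of connections with Hitchin monodromy}\label{sec:limit}

\subsection{Periods}
For $b\in B'$ put $V_b=H^1(S_b,\ft_\R)^W$. By Hodge theory each $v\in V_b$ equals $[\im\eta]$ for a unique $W$-equivariant holomorphic $\ft$-valued $1$-form $\eta$. By (C2), the map $v\mapsto[\bar\eta]$ is a real linear isomorphism
\[
V_b\longrightarrow(H^{0,1}(S_b)\otimes\ft)^W=H^1(\Sigma,\fc_b).
\]
In particular $\dim_\R V_b=2d$. Composing with (C3), we get a covering map
\[
\mathcal E_b\colon V_b\longrightarrow\chi^{-1}(b).
\]

Let $\mathcal L$ be the sheaf on $\Sigma$ of equivariant locally constant functions from $S_b$ to the lattice $\{u\in\ft_\R:\exp(2iu)=1\}$. Then $V_b=H^1(\Sigma,\mathcal L\otimes\R)$, and the image $\Lambda_b$ of $H^1(\Sigma,\mathcal L)$ is a lattice of full rank. Over a small ball in $B'$ the family of cameral curves is topologically trivial. We use this to identify all $(V_b,\Lambda_b)$ with one pair $(V,\Lambda)$, and define on the ball the period map
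\[
\Pi(b)=[\im\lambda_b]\in V.
\]
The following fact is standard.

\begin{lemma}\label{period}
The map $\Pi$ is a local diffeomorphism.
\end{lemma}

\begin{proof}
Given a tangent vector $\dot b\neq0$, let $\dot\lambda$ be the derivative of $\lambda_b$ over fixed points of $\Sigma$. By \eqref{local}, near a ramification point $\dot\lambda=d(z^{1/2}\dot z\,\alpha^\vee+\dot\mu)$. So $\dot\lambda$ is holomorphic on all of $S_b$. It is nonzero because $p_j(\lambda_b)=b_j$. Hence $d\Pi(\dot b)=[\im\dot\lambda]\neq0$. The dimensions agree.
\end{proof}

\subsection{The limit theorem}
We regard a flat connection as a point of $\M_1$, with the holomorphic structure given by its $(0,1)$-part.

\begin{theorem}\label{limit}
Let $b_n\to b_\infty$ in $B'$, let $t_n\to+\infty$, and let $\ell_n\in\Lambda$. If $t_n\Pi(b_n)-\ell_n\to v$ in $V$, then
\[
\frac1{2t_n}\cdot[\nabla_{t_n\cdot b_n}]\longrightarrow\mathcal E_{b_\infty}(v)\quad\text{in }\M.
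\]
\end{theorem}

\begin{proof}
We keep the notation of Section \ref{sec:metric}. It suffices to show that every subsequence has a further subsequence with this limit. Write
\[
t\lambda=\omega+\eta
\]
with equivariant holomorphic forms such that $[\im\omega]=\ell_n$. Then $[\im\eta]\to v$, so $\eta$ converges to the form $\eta_\infty$ on $S_{b_\infty}$ that represents $v$.

Cover $\Sigma$ by small discs, including the discs $D$ of Proposition \ref{inner}, and choose equivariant primitives $F_\omega$ of $\omega$ over them. Since $[\im\omega]\in\Lambda$, the constants can be chosen so that the functions $\im F_\omega$ differ on overlaps by sections of $\mathcal L$. The expressions
\[
\gamma_\omega=\exp(F_\omega-\ol F_\omega)
\]
then define a single gauge transformation of $P_0$ away from the branch points. It is $h^\circ$-unitary and fixes $\fc$ pointwise. By Lemma \ref{close},
\begin{equation}\label{outer}
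\nabla.\gamma_\omega=\nabla^\circ+\omega-\bar\omega+o(1)=A^\circ+2t\Phi-\eta+\bar\eta+o(1),
\end{equation}
locally uniformly away from the branch points of $b_\infty$.

On a disc $D$, the function $F_\eta=tF-F_\omega$ is a primitive of $\eta$ and a holomorphic section of $\fc$. Its value at the ramification point lies in $\ker\alpha$. Without changing $\gamma_\omega$, we can alter the real part of this value arbitrarily, and its imaginary part by a lattice of full rank in $\ft_\R\cap\ker\alpha$. So we may assume it is bounded. Along a subsequence, $F_\eta$ then converges to a primitive $F_\infty$ of $\eta_\infty$.

Now describe $\nabla$ by the gauge $\gamma$ of Proposition \ref{inner} on the discs $D$, and by $\gamma_\omega$ outside smaller concentric discs. By \eqref{outer} and Proposition \ref{inner}, the pair $(\nabla^{0,1},\frac1{2t}\nabla^{1,0})$ converges in these gauges to
\[
(\dbar+\bar\eta_\infty,\Phi_{b_\infty})\ \text{ outside},\qquad(\dbar,\Phi_{b_\infty})\ \text{ on }D.
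\]
On the annuli, the transition functions satisfy
\[
\gamma_\omega^{-1}\gamma=\exp(F_\eta-\ol F_\eta)\exp\bigl(-t(F-\ol F)\bigr)\gamma\longrightarrow\exp(F_\infty-\ol F_\infty).
\]

It remains to identify the Higgs bundle defined by these limits. Shrinking the discs slightly, choose a cut-off function $\psi$ that equals $1$ on each $D$ and is supported where $F_\infty$ is defined. Change the gauge by $\exp(-F_\infty)$ on $D$ and by $\exp(-\psi\ol F_\infty)$ outside. The transition functions become $1$, and we obtain $(P_0,\dbar+\xi,\Phi_{b_\infty})$, where
\[
\xi=\bar\eta_\infty-\dbar(\psi\ol F_\infty)
\]
vanishes on the discs. On $S_{b_\infty}$ this form is cohomologous to $\bar\eta_\infty$. So the Higgs bundle is $\mathcal E_{b_\infty}(v)$, and (C4) completes the proof.
\end{proof}

\subsection{Zariski density}

\begin{lemma}\label{dense}
For $b\in B'$ the image of $\rho_b$ is Zariski dense in $G$.
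\end{lemma}

\begin{proof}
The Zariski closure $L$ of the image is reductive. By Corlette's existence theorem \cite{Co} for $L$ and the uniqueness of the harmonic metric, $(P_0,\Phi_b)$ is induced from an $L$-Higgs bundle. This gives an $\ad\Phi_b$-invariant holomorphic splitting $\ad P_0=\mathfrak l\oplus\mathfrak m$, where $\mathfrak l$ is a bundle of algebraic subalgebras containing the values of $\Phi_b$.

By \eqref{nondeg}, outside a countable set of points no nonzero integral weight vanishes on $\lambda_b$. At such points the smallest algebraic subalgebra containing the value of $\Phi_b$ is the Cartan subalgebra $\fc_b$. By continuity, $\fc_b\subset\mathfrak l$ everywhere. Hence $\ad\Phi_b\colon\mathfrak m\to\mathfrak m\otimes K$ is injective on every fiber, and so is an isomorphism. Comparing degrees gives $\mathfrak m=0$.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection*{Proof of Theorem \ref{main}}
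Hitchin representations are irreducible and define topologically trivial bundles, as recalled in Section \ref{ss:section}. So (1) implies (2).

Assume (2). Being topologically trivial, $P$ lifts to the simply connected cover of $G$. The lift has the same connections, and irreducibility is unaffected. Hitchin representations project to Hitchin representations with the same differentials. So we may assume that $G$ is simply connected.

Let $Y$ be any slice. Take $\sigma$, $U$ and $k$ from Proposition \ref{dominance}, and fix $b_\infty\in U$. Near $\sigma(0,b_\infty)$ choose holomorphic coordinates $(\hbar,\beta,w)\in\C\times B\times\C^d$ on $\M$, with $\beta=\chi$ on $\M_0$ and $w=0$ at this point. By the inverse function theorem, the image of $\sigma$ is locally parametrized as
\[
(\hbar,\beta,w)=(s^k,\beta,\phi(s,\beta)),
\]
with $\phi$ holomorphic and $\phi(0,b_\infty)=0$. Hence a nearby point $m$ with $\hbar(m)>0$ lies in $\hbar(m)\cdot[Y]$ whenever
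\begin{equation}\label{equation}
w(m)-\phi\bigl(\hbar(m)^{1/k},\beta(m)\bigr)=0.
\end{equation}

Choose $v_0\in V$ with $\mathcal E_{b_\infty}(v_0)=\sigma(0,b_\infty)$. Let $Q$ be a closed ball around $v_0$, so small that its translates by $\Lambda$ are disjoint and $w\circ\mathcal E_{b_\infty}$ embeds it in $\C^d$. Let $\Pi^{-1}$ be the local inverse given by Lemma \ref{period}.

\smallskip
\emph{Claim. There is $\delta>0$ with the following property. For all large $t$ and all $\ell\in\Lambda$ with $|\ell-t\Pi(b_\infty)|<\delta t$, there is $v\in Q$ such that $b=\Pi^{-1}((\ell+v)/t)$ satisfies $[\nabla_{t\cdot b}]\in[Y]$.}
\smallskip

Otherwise there are $t_n\to\infty$ and $\ell_n\in\Lambda$, with $\ell_n/t_n\to\Pi(b_\infty)$, for which no such $v$ exists. Define continuous maps on $Q$ by
\[
b_n(v)=\Pi^{-1}\Bigl(\frac{\ell_n+v}{t_n}\Bigr),\qquad m_n(v)=\frac1{2t_n}\cdot[\nabla_{t_n\cdot b_n(v)}].
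\]
By Theorem \ref{limit}, $m_n(v_n)\to\mathcal E_{b_\infty}(v)$ whenever $v_n\to v$. So $m_n\to\mathcal E_{b_\infty}$ uniformly on $Q$. The left side of \eqref{equation}, evaluated at $m_n(v)$, therefore converges uniformly to $w(\mathcal E_{b_\infty}(v))$. This limit is an embedding of the $2d$-dimensional ball $Q$ in $\C^d$ which vanishes at the center. By invariance of the Brouwer degree, for large $n$ some $m_n(v)$ solves \eqref{equation}. Then $[\nabla_{t_n\cdot b_n(v)}]\in[Y]$. This contradiction proves the claim.

Each $b$ in the claim gives a connection in $Y\subset\Conn(P)$ with monodromy $\rho_{t\cdot b}$. This representation is Hitchin, and it is Zariski dense by Lemma \ref{dense}. So (1) holds. As $Y$ was an arbitrary slice, Lemma \ref{slice} shows that such connections are Zariski dense in $\Conn(P)$.

Finally, for fixed large $t$ the claim applies to at least $c't^{2d}$ lattice points $\ell$. They give distinct points $b$, because the sets $\ell+Q$ are disjoint. The corresponding representations are pairwise non-conjugate and satisfy $|\rho_{t\cdot b}|\leq Ct$. Taking $t=T/C$ gives the lower bound.
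\qed

\subsection*{Proof of Corollary \ref{cor1}}
We must find an irreducible connection on a polystable bundle $P$. By \cite{Ra}, $P$ has a holomorphic connection $\nabla^0$ whose monodromy has compact closure $L$. Suppose that $\nabla^0+\Psi$ is reducible. Then it preserves a subbundle $\fq\subset\ad P$ of proper parabolic subalgebras. This subbundle has degree zero, so it is also parallel for the unitary connection $\nabla^0$. Parabolic subalgebras are their own normalizers, hence $\Psi\in H^0(\Sigma,\fq\otimes K)$.

The $\nabla^0$-parallel subbundles $\fq$ are the fixed points of $L$ in finitely many flag varieties. They form a smooth projective variety whose dimension at $\fq$ is $h^0(\mathcal N)$, where $\mathcal N=\ad P/\fq$. The bundle $\mathcal N$ is a unitary flat direct summand of $\ad P$. So $H^0(\Sigma,\fq\otimes K)$ has codimension
\[
h^0(\mathcal N\otimes K)=(g-1)\,\mathrm{rank}\,\mathcal N+h^0(\mathcal N)>h^0(\mathcal N)
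\]
in $H^0(\Sigma,\ad P\otimes K)$. Thus the general $\Psi$ gives an irreducible connection, and Theorem \ref{main} applies.
\qed

\begin{remark}\label{semistable}
Consider the extension $0\to\OO_\Sigma\to E\to\OO_\Sigma^{\oplus g}\to0$ given by $(0,1)$-forms $a_1,\dots,a_g$ that represent a basis of $H^1(\Sigma,\OO_\Sigma)$. It is semistable. It has holomorphic $\SL(g+1,\C)$-connections, since the $a_j$ can be taken closed. For any such connection, let $(\beta_1,\dots,\beta_g)$ be the second fundamental form of $\OO_\Sigma$. Flatness forces each $\beta_i\wedge a_j$ to be exact, so $\beta_i=0$ by Serre duality. Hence all connections on $E$ are reducible, and none has Hitchin monodromy.
\end{remark}

\subsection*{Proof of Corollary \ref{cor2}}
Apply Corollary \ref{cor1} to the trivial bundle. The monodromy $\rho$ is discrete and faithful \cite{La,FG}; let $\Gamma$ be its image. A parallel section over the universal cover is a holomorphic $\rho$-equivariant map $\widetilde\Sigma\to G$. It descends to a map $\Sigma\to G/\Gamma$ which induces $\rho\colon\pi_1(\Sigma)\to\Gamma=\pi_1(G/\Gamma)$.
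\qed

\medskip
We end with a problem. The count in Theorem \ref{main} is only a lower bound, and the proof says nothing about connections whose differentials are close to $B\setminus B'$. Is the number of Hitchin representations with $|\rho|\leq T$ and underlying bundle $P$ always finite, and asymptotic to a constant times $T^{(2g-2)\dim G}$?

\appendix

\section{The model connection and the Airy equation}

The Higgs field $\varphi$ on $\OO_\C^{\oplus2}$ has a rotationally symmetric harmonic metric; see \cite{MTW} and \cite[\S3]{MSWW}. More precisely, there is a function $u(r)$, with $u$ and $u'$ of size $O(e^{-cr^{3/2}})$ as $r\to\infty$, such that for each $t>0$
\begin{equation}\label{fiducial}
H_t=\diag\bigl(|z|^{-1/2}e^{-u(t^{2/3}|z|)},\ |z|^{1/2}e^{u(t^{2/3}|z|)}\bigr)
\end{equation}
is a smooth metric on $\C$ that is harmonic for $t\varphi$. Smoothness at $0$ and the decay of $u$ give
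\begin{equation}\label{size}
C^{-1}(|z|+t^{-2/3})\leq|z|\,e^{2u(t^{2/3}|z|)}\leq C(|z|+t^{-2/3}).
\end{equation}
Let $\nabla^{(t)}$ be the flat connection of $(t\varphi,H_t)$. On the universal cover of $\C^*$ put
\[
\zeta=\tfrac23z^{3/2},\qquad v_\pm=\tfrac1{\sqrt2}\,(z^{1/4},\pm z^{-1/4})^{\mathsf T}.
\]
The frame $(v_+,v_-)$ is holomorphic and $H^\circ$-unitary, and $\varphi v_\pm=\pm v_\pm\,d\zeta$. One turn around the origin increases $\arg\zeta$ by $3\pi$ and takes $v_\pm$ to $iv_\mp$. So $U_tv_\pm=e^{\pm t(\zeta-\bar\zeta)}v_\pm$ defines an $H^\circ$-unitary gauge transformation $U_t$ over $\C^*$.

\begin{lemma}\label{airy}
There are smooth maps $\gamma_t\colon\C\to\SL(2,\C)$ with $\nabla^{(t)}.\gamma_t=d+2t\varphi$, such that $U_t^{-1}\gamma_t\to1$ uniformly on compact subsets of $\C^*$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Pulling back by $z\mapsto t^{2/3}z$ and gauging by $\diag(t^{1/6},t^{-1/6})$ preserves $H^\circ$ and takes $(\varphi,H_1,U_1)$ to $(t\varphi,H_t,U_t)$. So it suffices to find $\gamma_1$ such that $U_1^{-1}\gamma_1\to1$ in the norm of $H^\circ$ as $z\to\infty$.

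Put $w_\pm=U_1v_\pm$ for the connection $\nabla^{(1)}$, and $w_\pm=v_\pm$ for the Airy connection $d+2\varphi$. In the frame $(w_+,w_-)$ the first connection is
\begin{equation}\label{asymp}
d+2\sigma_3\,d\zeta+R,\qquad R=O(|\zeta|^{-2}\,|d\zeta|),
\end{equation}
by the decay of $u$. The second is $d+2\sigma_3\,d\zeta+\sigma_1\,d\zeta/(6\zeta)$. It also takes the form \eqref{asymp} after the change of frame $1-\sigma_3\sigma_1/(24\zeta)$, which tends to $1$.

We claim that for either connection and each $j\in\Z$ there is a unique parallel section $y_j$ with
\begin{equation}\label{recessive}
y_j=e^{\mp2\zeta}\bigl(w_\pm+o(1)\bigr),\qquad\pm1=(-1)^j,
\end{equation}
uniformly as $\zeta\to\infty$ in $|\arg\zeta-j\pi|\leq\pi$. By symmetry take $j=0$. In the frame of \eqref{asymp} write $y_0=e^{-2\zeta}f$, and consider
\[
f(\zeta)=\begin{pmatrix}1\\0\end{pmatrix}+\int_\zeta^{+\infty}\diag\bigl(1,e^{4(\zeta-\zeta')}\bigr)\,R(\zeta')f(\zeta').
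\]
The path follows a circular arc to the positive real axis, and then that axis. Along it $\mathrm{Re}\,\zeta'$ is nondecreasing, so the kernel is bounded, and $\int|R|=O(|\zeta|^{-1})$. Solve the equation on the real axis by iteration, and extend $y_0$ by flatness. The equation then holds along every such path, and gives $f=(1,0)^{\mathsf T}+O(|\zeta|^{-1})$. Uniqueness holds because on the ray $\arg\zeta=j\pi$ the section $y_j$ decays while $y_{j+1}$ grows.

Both connections are flat on all of $\C$, so each $y_j$ is single-valued. Uniqueness then gives $y_{j+3}=iy_j$. Since $w_+\wedge w_-=-1$, formula \eqref{recessive} gives $y_j\wedge y_{j+1}=(-1)^{j+1}$. These relations force $y_2=y_0+iy_1$ for both connections. Let $\gamma_1$ take the sections $y_0,y_1$ of $d+2\varphi$ to those of $\nabla^{(1)}$. Then $\det\gamma_1=1$, we have $\nabla^{(1)}.\gamma_1=d+2\varphi$, and $\gamma_1$ matches the sections $y_j$ for all $j$. On the sector $j\pi\leq\arg\zeta\leq(j+1)\pi$, formula \eqref{recessive} for $j$ and $j+1$ yields
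\[
\gamma_1\bigl(v_\pm+o(1)\bigr)=U_1\bigl(v_\pm+o(1)\bigr)
\]
for both signs. Three consecutive sectors cover $\C^*$, so $U_1^{-1}\gamma_1\to1$.
\end{proof}

\end{document}
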